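\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vt}{\vartheta}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\inter}{int}

\title{Optimal Asymmetric Complexity Bounds for\\ Primal-Dual Interior-Point Methods on General Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a primal-dual pair of conic problems, and let $\vt$ be the smaller of the barrier parameters of its two feasible sets. Nesterov proved that, on symmetric cones, his long-step method with dual centering needs $O(\sqrt{\vt}\ln\frac1\epsilon)$ iterations. He asked whether such bounds exist for other cones and other proximity measures. We prove this bound for every proper cone, every normal barrier and the whole range of parameters of the method. It also holds for other proximity measures, including the classical Euclidean one of Linear Optimization.

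We then show that the bound is optimal. Every method, deterministic or randomized, that learns the cone through local oracles for the primal and the dual barriers needs $\Omega(\sqrt{\vt}\ln\frac1\epsilon)$ calls in the worst case. The method may query arbitrary points and use derivatives of any order. In particular, the classical estimate $O(\sqrt{\nu}\ln\frac1\epsilon)$ for minimizing a linear function with a black-box $\nu$-self-concordant barrier cannot be improved.
\end{abstract}

\noindent{\bf Keywords:} Conic optimization, self-concordant barriers, predictor-corrector methods, nonsymmetric cones, lower complexity bounds.

\medskip\noindent{\bf Mathematics Subject Classification:} 90C51, 90C25, 90C60

\section{Introduction}

\noindent{\bf Motivation.} A conic problem equipped with a $\nu$-normal barrier can be solved in $O(\sqrt\nu\ln\frac1\epsilon)$ Newton steps \cite{NN}. This is also the standard guarantee for primal-dual predictor-corrector schemes \cite{MTY,LongStep,TW}, including recent methods for nonsymmetric cones \cite{DTV,ZFD}. However, the restrictions of the barriers to the primal and the dual feasible sets have their own parameters $\nu_g$ and $\nu_\zeta$, and the value
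\[
\vt=\min\{\nu_g,\nu_\zeta\}
\]
can be much smaller than $\nu$. A short-step method applied to the simpler problem profits from this, but it gives up the long primal-dual steps.

In \cite{Asym}, Nesterov proposed a long-step primal-dual method that performs its centering in the dual space only. He obtained the bound $O(\sqrt\nu\ln\frac1\epsilon)$ for general cones, and $O(\sqrt\vt\ln\frac1\epsilon)$ for symmetric ones. The second proof relies on an identity for self-scaled barriers. Section~10 of \cite{Asym} asks for asymmetric bounds on other cones and for other proximity measures, and notes that the latter question is open already in Linear Optimization (LO).

Our first result (Theorem~\ref{th-up} and Corollary~\ref{cor-nb}) answers both questions. The same method has the bound $O(\sqrt\vt\ln\frac1\epsilon)$ on all cones. The reason is that the proximity measure is invariant under separate rescaling of the primal and the dual points. After a suitable rescaling, both points move by a multiple of the shorter component of the affine-scaling direction. We also remove the conditions of \cite{Asym} that link the two parameters of the method. For the asymmetric bound, they excluded the value $\beta=0.2$ used there in the experiments.

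The next question is whether any method can do better. The lower bounds known to us restrict the trajectory of the method. Nesterov and Todd \cite{NT} treat short steps. Todd and Ye \cite{TY} prove a bound of order $n^{1/3}$ for a class of long-step methods in LO. Redundant Klee--Minty cubes give almost $n^{1/2}$ steps for methods that stay near the central path \cite{DNT,MT}, and \cite{AGV} gives a bound exponential in the dimension for path-following with any barrier. Oracle bounds for second-order methods, such as \cite{ASS}, concern functions with Lipschitz derivatives.

Our second result (Theorem~\ref{th-low}) is a lower bound $\Omega(\sqrt\vt\ln\frac1\epsilon)$ with no restriction on the trajectory. It holds even when both the barrier and its conjugate are available, although one value of the conjugate already solves an auxiliary minimization problem. To the best of our knowledge, the bound is new even for $\vt=\nu$ and a single oracle. Hiding information in nested rescaled copies of a problem goes back to Nemirovski and Yudin \cite{NY}, and a chain that alternates between two oracles appears in \cite{WS}. Our task is to realize these ideas by a conjugate pair of barriers whose parameter does not grow with the length of the chain.

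\medskip\noindent{\bf Contents.} Section~\ref{sc-not} collects the standard facts. In Section~\ref{sc-pred}, we analyze the predictor step on a general cone. Section~\ref{sc-met} contains the upper bounds, and an example showing that they are sharp for this method in Semidefinite Optimization (SDO). In Section~\ref{sc-hard}, we construct a family of barriers that is closed under conjugation and under a gluing operation. It yields the lower bound of Section~\ref{sc-low}. Section~\ref{sc-conc} discusses the scope of the results. The verification of self-concordance is in the Appendix.

\section{Notations and Generalities}\label{sc-not}

Let $\E$ be a finite-dimensional space with dual $\E^*$. All functions equal $+\infty$ outside their domains. For a self-concordant function $f$ with nondegenerate Hessian, we write $\|h\|_x=\la\nabla^2f(x)h,h\ra^{1/2}$ for $h\in\E$, and use the same symbol for the dual norm on $\E^*$. Put
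\[
\omega(r)=r-\ln(1+r),\qquad \omega_*(r)=-r-\ln(1-r),\qquad \omega_3(r)=\omega_*(r)-\tfrac12r^2 ,
\]
with $\omega_*(r)=+\infty$ for $r\ge1$. We use the following facts (see \cite{NN}, \cite[Chapter 5]{Lect} and \cite[Section 2]{Asym}). If $r=\|h\|_x$, then
\begin{equation}\label{eq-sc}
\omega(r)\le f(x+h)-f(x)-\la\nabla f(x),h\ra\le\omega_*(r).
\end{equation}
If $r<1$, then for all $u\in\E$
\begin{equation}\label{eq-sc2}
\|u\|_{x+h}\le\frac{\|u\|_x}{1-r},\qquad \|\nabla f(x+h)-\nabla f(x)-\nabla^2f(x)h\|_x\le\frac{r^2}{1-r}.
\end{equation}
The number $\|\nabla f(x)\|_x$ is the Newton decrement. A damped Newton step decreases $f$ by at least $\omega(\|\nabla f(x)\|_x)$, and $f(x)-\inf f\le\omega_*(\|\nabla f(x)\|_x)$. The function $f$ is a barrier with parameter $\nu_f\ge1$ if $\la\nabla f(x),h\ra^2\le\nu_f\|h\|_x^2$ for all $x\in\dom f$ and $h\in\E$. In this case
\begin{equation}\label{eq-err}
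\|tc+\nabla f(x)\|_x\le\tfrac14\quad\Longrightarrow\quad \la c,x\ra-\inf_{\dom f}\la c,\cdot\ra\le\frac{2\nu_f}{t}\qquad(t>0).
\end{equation}

A self-concordant barrier $F$ for a proper cone $K$ is {\em $\nu$-normal} if $F(\tau x)=F(x)-\nu\ln\tau$ for $\tau>0$. Then $\nabla^2F(x)x=-\nabla F(x)$ and $\|x\|_x^2=\nu$. The conjugate $F_*(s)=\sup_x[-\la s,x\ra-F(x)]$ is a $\nu$-normal barrier for $K^*$. The map $-\nabla F$ is a bijection from $\inter K$ onto $\inter K^*$, and for $s=-\nabla F(x)$ we have
\begin{equation}\label{eq-conj}
x=-\nabla F_*(s),\qquad F(x)+F_*(s)=-\nu,\qquad \nabla^2F_*(s)=[\nabla^2F(x)]^{-1}.
\end{equation}

We consider the pair of problems
\begin{equation}\label{prob}
f^*=\min\{\la c,x\ra:\ Ax=b,\ x\in K\}=\max\{\la b,y\ra:\ s+A^*y=c,\ s\in K^*\}.
\end{equation}
As in \cite{Asym}, both are strictly feasible, $b\ne0$, and $(A^*,c)$ has full column rank. An {\em $\epsilon$-solution} of either problem is a feasible point whose objective value is within $\epsilon$ of $f^*$. Let $g$ be the restriction of $F$ to $\{Ax=b\}$, and let $\zeta(y)=F_*(c-A^*y)$. Their barrier parameters are $\nu_g,\nu_\zeta\in[1,\nu]$. The point of the central path with parameter $t>0$ is formed by the minimizers of
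\[
f_t(x)=t\la c,x\ra+g(x),\qquad \psi_t(y)=\zeta(y)-t\la b,y\ra .
\]
The {\em functional proximity measure} \cite{LongStep} is
\begin{equation}\label{def-om}
\Omega(x,s)=\min_{t>0}\big[\la ts,x\ra+F(x)+F_*(ts)\big]=\nu\ln\frac{\la s,x\ra}{\nu}+F(x)+F_*(s)+\nu .
\end{equation}
It does not change when $x$ and $s$ are multiplied by independent positive factors. For a strictly feasible $z=(x,y,s)$, we write $\Omega(z)$, and denote the minimizer in (\ref{def-om}) by $t(z)=\nu/\la s,x\ra$. Then \cite[Section 3]{Asym}
\begin{equation}\label{eq-split}
\Omega(z)=[f_t(x)-\min f_t]+[\psi_t(y)-\min\psi_t],\qquad t=t(z).
\end{equation}

\section{Predictor step for general cones}\label{sc-pred}

Fix $\beta\in(0,\frac14]$, $t>0$ and $y\in\dom\zeta$. Assume that the Newton direction is short:
\begin{equation}\label{eq-d}
d=[\nabla^2\zeta(y)]^{-1}\nabla\psi_t(y),\qquad \|d\|_y\le\beta .
\end{equation}
Let $s=c-A^*y$ and $H=\nabla^2F_*(s)$. The Dual Gambit Rule and the affine-scaling direction of \cite{Asym} are
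\begin{equation}\label{eq-gambit}
\begin{aligned}
\hat y&=y+d,&\quad \hat s&=s-A^*d,&\quad \hat x&=\tfrac1tH\hat s,\\
\Delta y&=t[\nabla^2\zeta(y)]^{-1}b,& \Delta s&=-A^*\Delta y,& \Delta x&=-\hat x-\tfrac1tH\Delta s .
\end{aligned}
\end{equation}
We study the points $z(\alpha)=\hat z+\alpha\Delta z$ for $\alpha\in[0,1)$.

Equip $\E^*$ with the scalar product $(u,v)=\la u,Hv\ra$ and its norm $\|\cdot\|$. Put
\[
h=\hat s-s,\qquad q=-\Delta s,\qquad p=\hat s-q,\qquad \rho=\min\{\|p\|,\|q\|\}.
\]
Since $\nabla\zeta(y)=AHs$ and $\nabla^2\zeta(y)=AHA^*$, we have $\|h\|\le\beta$ and $AH\hat s=AHq=tb$. Hence $AHp=0$, so $p$ is orthogonal to $q$ and to $h$. The points
\begin{equation}\label{eq-line}
s(\alpha)=p+(1-\alpha)q,\qquad tx(\alpha)=H\big((1-\alpha)p+q\big)
\end{equation}
satisfy the linear constraints of (\ref{prob}), and
\begin{equation}\label{eq-t}
t(z(\alpha))=\frac{\nu\,t}{(1-\alpha)\|\hat s\|^2}.
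\end{equation}
Finally, let $\bar x=Hs=-\nabla F_*(s)$. By (\ref{eq-conj}), $\nabla F(\bar x)=-s$ and $\|Hu\|_{\bar x}=\|u\|$ for all $u\in\E^*$.

\begin{lemma}\label{lm-rho}
We have $\|q\|\le\sqrt{\nu_\zeta}+\beta$ and $\|p\|\le\frac{\sqrt{\nu_g}+\beta^2}{1-\beta}$. Consequently, $1+\rho\le3\sqrt\vt$.
\end{lemma}
\begin{proof}
Similar estimates appear in \cite{Asym}. First, $\|q\|=\|tb\|_y\le\|\nabla\zeta(y)\|_y+\beta$. Next, $t\hat x=\bar x+Hh$, so $\hat x$ is strictly feasible. By (\ref{eq-sc2}), $\|\nabla F(t\hat x)+s-h\|\le\frac{\beta^2}{1-\beta}$. Since $(s-h,p)=\|p\|^2$ and $Hp\in\ker A$, we get
\[
\|p\|^2-\frac{\beta^2}{1-\beta}\|p\|\le-\la\nabla F(t\hat x),Hp\ra\le\sqrt{\nu_g}\,\|Hp\|_{t\hat x}\le\frac{\sqrt{\nu_g}}{1-\beta}\|p\|.
\]
The middle inequality is the barrier inequality for $g$ at $\hat x$, divided by $t$. Thus $\rho\le\frac43\sqrt\vt+\frac14$, and it remains to use $\vt\ge1$.
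\end{proof}

The next lemma replaces the identity for self-scaled barriers used in \cite{Asym}.

\begin{lemma}\label{lm-key}
Let $\tau=\frac{\alpha}{1-\alpha}$ and $r=\tau\rho$. If $\beta+r<1$, then $z(\alpha)$ is strictly feasible and
\begin{equation}\label{eq-key}
\Omega(z(\alpha))\le\tfrac12(2\beta+\alpha r)^2+2\omega_3(\beta+r).
\end{equation}
\end{lemma}
\begin{proof}
By (\ref{eq-line}), the points $x(\alpha)$ and $s(\alpha)$ are positive multiples of $H(s+v)$ and $s+u$ for each of the two choices
\begin{equation}\label{eq-uv}
u=h-\alpha q,\quad v=h+\tau q\qquad\text{and}\qquad u=h+\tau p,\quad v=h-\alpha p .
\end{equation}
Take the first one if $\rho=\|q\|$, and the second one otherwise. Since $\tau-\alpha=\alpha\tau$, we have
\[
\|u\|,\|v\|\le\beta+r<1,\qquad \|u+v\|\le2\beta+\alpha r .
\]
By (\ref{eq-sc}), both points are interior, and
\begin{align*}
F(H(s+v))&\le F(\bar x)-(s,v)+\omega_*(\|v\|),\\
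F_*(s+u)&\le F_*(s)-(s,u)+\omega_*(\|u\|),\\
\la s+u,H(s+v)\ra&=\nu+(s,u+v)+(u,v).
\end{align*}
Add these relations, and use (\ref{def-om}) and $F(\bar x)+F_*(s)=-\nu$. This gives
\[
\Omega(z(\alpha))\le(u,v)+\omega_*(\|u\|)+\omega_*(\|v\|)=\tfrac12\|u+v\|^2+\omega_3(\|u\|)+\omega_3(\|v\|).\qedhere
\]
\end{proof}

By (\ref{eq-t}), the passage to $\hat z$ may decrease the penalty parameter, and the step must first compensate for this loss. For $\delta>0$, define
\begin{equation}\label{def-par}
\bar\Omega=\delta+\omega_*\Big(\frac{2\beta}{(1-\beta)^2}\Big),\qquad \gamma=\tfrac1{10}\min\{1,\delta\}.
\end{equation}
The level $\bar\Omega$ is the one used in \cite{Asym}. Define the {\em safe step} $\bar\alpha$ by
\begin{equation}\label{def-safe}
\frac1{1-\bar\alpha}=\kappa\Big(1+\frac{\gamma}{1+\rho}\Big),\qquad \kappa=\max\Big\{1,\frac{\|\hat s\|^2}{\nu}\Big\}.
\end{equation}

\begin{lemma}\label{lm-safe}
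We have $\bar\alpha\le\frac12$. For all $\alpha\in[0,\bar\alpha]$, the point $z(\alpha)$ is strictly feasible and $\Omega(z(\alpha))<\bar\Omega$.
\end{lemma}
\begin{proof}
We claim that
\begin{equation}\label{eq-kappa}
\kappa\le(1+\beta)^2,\qquad (\kappa-1)\rho\le\beta(1+\beta).
\end{equation}
The first inequality follows from $\|\hat s\|\le\sqrt\nu+\beta$. For the second one, note that $\nu=\|p\|^2+\|q-h\|^2$. Therefore
\[
\|p\|\,(\|\hat s\|^2-\nu)=\|p\|\,(\|q\|^2-\|q-h\|^2)\le2\beta\|p\|\,\|q-h\|+\beta^2\|p\|\le(\beta+\beta^2)\nu .
\]

Let $\alpha\le\bar\alpha$. By (\ref{def-safe}) and (\ref{eq-kappa}),
\[
\alpha\le1-\frac1\kappa+\gamma\le\frac{2\beta}{1+\beta}+\gamma\le\frac12,\qquad r\le\beta(1+\beta)+1.6\gamma .
\]
Put $\beta_1=2\beta+\beta^2$. Since $\beta\le\frac14$ and $\gamma\le\frac1{10}$, we obtain
\[
2\beta+\alpha r\le2\beta(1+\beta)+1.2\gamma<\tfrac34,\qquad \beta+r\le\beta_1+1.6\gamma<\tfrac34 .
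\]
On $[0,\frac34]$, the derivative of $\omega_3$ is at most $\frac94$. Hence Lemma~\ref{lm-key} gives
\[
\Omega(z(\alpha))\le2\beta^2(1+\beta)^2+2\omega_3(\beta_1)+8.1\gamma .
\]
Here $8.1\gamma<\delta$. Further, $\beta_2=\frac{2\beta}{(1-\beta)^2}\ge\beta_1$, so $\omega_*(\beta_2)\ge\frac12\beta_2^2+\omega_3(\beta_1)$. It remains to show that $\omega_3(\beta_1)\le\frac12\beta_2^2-2\beta^2(1+\beta)^2$. By the power series of $(1-\beta)^{-4}$, the right-hand side is at least $\beta^3(4+18\beta+40\beta^2)$. On the other hand,
\[
\frac{\omega_3(\beta_1)}{\beta^3}\le\frac{(2+\beta)^3}{3(1-2\beta-\beta^2)}\le3+24\beta\le4+18\beta+40\beta^2 .
\]
The middle inequality holds at $\beta=0$ and $\beta=\frac14$, and its left-hand side is convex, being a power series with positive coefficients.
\end{proof}

\section{Asymmetric bounds for the predictor-corrector method}\label{sc-met}

We state the method of \cite[Section 6]{Asym} with a free choice of the step size.
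\begin{equation}\label{met}
\fbox{\begin{minipage}{0.84\textwidth}
\begin{center}{\sc Predictor-Corrector Method with Dual Centering}\end{center}
{\bf Input:} $\beta\in(0,\frac14]$, $\delta>0$, and $(y_0,t_0)$ with $\|\nabla\psi_{t_0}(y_0)\|_{y_0}\le\beta$.

\smallskip
{\bf Iteration $k\ge0$.} Compute $d_k=[\nabla^2\zeta(y_k)]^{-1}\nabla\psi_{t_k}(y_k)$.

\smallskip
a) {\em Corrector.} If $\|d_k\|_{y_k}>\beta$, set $y_{k+1}=y_k-\frac{d_k}{1+\|d_k\|_{y_k}}$, $t_{k+1}=t_k$.

\smallskip
b) {\em Predictor.} Otherwise, form $\hat z_k$, $\Delta z_k$ and $\bar\alpha_k$ by (\ref{eq-gambit}) and (\ref{def-safe}). Choose $\alpha_k\in[\bar\alpha_k,1)$ such that $z_{k+1}=\hat z_k+\alpha_k\Delta z_k$ is strictly feasible. Set $t_{k+1}=t(z_{k+1})$.
\end{minipage}}
\end{equation}
No boundedness of the feasible sets is assumed. The initialization of \cite{Asym} near the analytic center gives one admissible input. We single out two step rules.
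\begin{itemize}
\item The {\em long step} of \cite{Asym} solves the equation $\Omega(\hat z_k+\alpha\Delta z_k)=\bar\Omega$. By Lemma~\ref{lm-safe}, every positive root exceeds $\bar\alpha_k$. If there is no root in $(0,1)$, then $\hat z_k+\Delta z_k$ is feasible with zero duality gap, and we stop.
\item The {\em safe step} $\alpha_k=\bar\alpha_k$ needs no values of $F$. An iteration then uses only the gradient and the Hessian of $F_*$ at one point.
\end{itemize}
Neither rule requires the knowledge of $\nu_g$ or $\nu_\zeta$.

\begin{theorem}\label{th-up}
Let $K$ be any proper cone with a $\nu$-normal barrier, and let $\beta\in(0,\frac14]$ and $\delta>0$ be arbitrary. Then every predictor step of method (\ref{met}) gives
\begin{equation}\label{eq-rate}
t_{k+1}\ge\Big(1+\frac{\gamma}{1+\rho_k}\Big)t_k\ge\Big(1+\frac{\gamma}{3\sqrt\vt}\Big)t_k,\qquad \vt=\min\{\nu_g,\nu_\zeta\}.
\end{equation}
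For $0<\epsilon<\nu/t_0$, a feasible point with duality gap at most $\epsilon$ is found within
\begin{equation}\label{eq-up}
\Big\lceil\frac{4\sqrt\vt}{\gamma}\,\ln\frac{\nu}{t_0\epsilon}\Big\rceil
\end{equation}
predictor steps. Each of them is followed by at most $\Omega(z_{k+1})/\omega(\beta)$ corrector steps. For the long and the safe steps, this number is at most $\bar\Omega/\omega(\beta)$.

For $\epsilon<2\vt/t_0$, an $\epsilon$-solution of the problem with the smaller barrier parameter is found within the bound (\ref{eq-up}) with $\nu$ replaced by $2\vt$.
\end{theorem}
\begin{proof}
Inequalities (\ref{eq-rate}) follow from (\ref{eq-t}), (\ref{def-safe}) and Lemma~\ref{lm-rho}. The gap at $z_{k+1}$ equals $\nu/t_{k+1}$, and $\ln(1+\frac{\gamma}{3\sqrt\vt})\ge\frac{\gamma}{4\sqrt\vt}$. This gives (\ref{eq-up}). By (\ref{eq-split}), $\psi_{t_{k+1}}(y_{k+1})-\min\psi_{t_{k+1}}\le\Omega(z_{k+1})$, and each corrector step decreases this residual by at least $\omega(\beta)$.

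Suppose that $\|d_k\|_{y_k}\le\beta$. Then the Newton decrement of $f_{t_k}$ at $\hat x_k$ is at most $(\frac{\beta}{1-\beta})^2<\frac14$ \cite[Section 4]{Asym}. By (\ref{eq-err}), the errors of $y_k$ and $\hat x_k$ are at most $2\nu_\zeta/t_k$ and $2\nu_g/t_k$, respectively. This proves the last statement.
\end{proof}

Now let the step be controlled by another proximity measure. This means that we fix a set $\cN$ of strictly feasible points, and take the largest step that keeps the predictor segment in $\cN$ (stopping if it reaches the optimal set). By Lemma~\ref{lm-safe}, {\em the bound (\ref{eq-up}) holds whenever $\cN$ contains $\{\Omega\le\bar\Omega\}$.} The level $\bar\Omega$ can be made arbitrarily small. Consider, for $\eta\in(0,1)$, the standard narrow and wide neighborhoods
\[
\cN_2=\{z:\ \|t(z)s+\nabla F(x)\|_x\le\eta\},\qquad
\cN^-_\infty=\{z:\ t(z)s+(1-\eta)\nabla F(x)\in K^*\}.
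\]
In LO with the logarithmic barrier, they are given by $\|t(z)xs-e\|_2\le\eta$ and $t(z)xs\ge(1-\eta)e$, where $e$ is the vector of ones \cite{MTY}.

\begin{corollary}\label{cor-nb}
Let $\bar\Omega\le\omega(\eta)$ and $L=1+\ln\frac{\nu}{t_0\epsilon}$. The following bounds hold with constants depending only on $\beta$, $\delta$ and $\eta$.
\begin{enumerate}
\item With $\cN_2$, the method needs $O(\sqrt\vt\,L)$ iterations in total.
\item With $\cN^-_\infty$, it needs $O(\sqrt\vt\,L)$ predictor steps. In LO, if the steps are truncated at $\frac12$, it needs $O(\vt L)$ iterations in total.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply (\ref{eq-sc}) to $F_*$ at the point $-\nabla F(x)$, with the increment $t(z)s+\nabla F(x)$. By (\ref{eq-conj}), the middle term equals $\Omega(z)$. Hence
\[
\{\Omega\le\omega(\eta)\}\subseteq\cN_2\subseteq\{\Omega\le\omega_*(\eta)\}.
\]
Also $\cN_2\subseteq\cN^-_\infty$, since the unit Dikin ellipsoid at $-\nabla F(x)$ lies in $K^*$. Theorem~\ref{th-up} now gives all statements except the last one.

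In LO, take $u,v$ as in the proof of Lemma~\ref{lm-key}, and put $w_i=(1+u_i/s_i)(1+v_i/s_i)$. These numbers are proportional to $x_i(\alpha)s_i(\alpha)$, and their mean is $\|\hat s\|^2/\nu\ge\frac12$. Thus $w_i\ge\frac12(1-\eta)$ in $\cN^-_\infty$, and
\[
w_i-1-\ln w_i=O\big(\min\{|w_i-1|,|w_i-1|^2\}\big)=O\big((u_i^2+v_i^2)/s_i^2\big).
\]
Summing and using (\ref{def-om}), we get $\Omega(z_{k+1})=O((\beta+\tau\rho)^2)$. By (\ref{eq-t}), $1+\tau\le\kappa\,t_{k+1}/t_k$, and $t_{k+1}/t_k\le4$ for $\alpha\le\frac12$. Hence (\ref{eq-kappa}) and Lemma~\ref{lm-rho} give $\Omega(z_{k+1})=O(1+\vt\ln\frac{t_{k+1}}{t_k})$. It remains to sum over the predictor steps.
\end{proof}

No choice of the steps improves the order of Theorem~\ref{th-up}, even on symmetric cones.

\begin{example}\label{ex-sdo}
For $n\ge64$, consider the SDO-problem in two variables
\[
\max\Big\{-y^{(2)}:\ \begin{pmatrix}1&y^{(1)}\\ y^{(1)}&y^{(2)}\end{pmatrix}\succeq0,\quad y^{(1)}I_n\succeq0\Big\}=0
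\]
with the standard barrier, so that $\vt\le\nu=n+2$. Put $a=y^{(1)}$, $u=y^{(2)}-a^2$ and $\varphi(w)=w-1-\ln w$. Then $\zeta=-\ln u-n\ln a+{\rm const}$, and
\[
\psi_t(y)-\min\psi_t=\varphi(tu)+\tfrac n2\varphi(2ta^2/n).
\]
At a predictor iteration this value is at most $\omega_*(\frac14)$. Hence $tu$ and $2ta^2/n$ belong to $[\frac12,2]$, and $u\le8a^2/n$. For a direction $\dot y$, put $\dot u=\dot y^{(2)}-2a\dot a$. Then
\[
\|\dot y\|_y^2=\frac{\dot u^2}{u^2}+\Big(\frac2u+\frac n{a^2}\Big)\dot a^2,\qquad \la b,\dot y\ra=-\dot u-2a\dot a .
\]
Thus $\dot u=-tu^2<0$ for $\Delta y$, and $|\dot u|\le\beta u$ for $d$. The new values after the predictor step satisfy $0<u_+\le(1+\beta)u-(a_+-a)^2$, and so $|a_+-a|\le4a/\sqrt n$. A corrector step has local norm less than one, so it obeys the same bound. Therefore one iteration decreases $\ln a$ by at most $8/\sqrt n$. Initially $a^2\ge\frac n{4t_0}$, while an $\epsilon$-solution has $a^2\le\epsilon$. Hence the method needs at least $\frac{\sqrt n}{16}\ln\frac{n}{4t_0\epsilon}$ iterations. \qed
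\end{example}

\section{A family of hard barriers}\label{sc-hard}

We now turn to arbitrary methods. The auxiliary notation of Sections~\ref{sc-pred} and~\ref{sc-met} is no longer in use. We start from a self-dual cone whose sections are simplices. We then bend one facet inwards, and continue by a linear image of any cone of the same family. To pass the bend, a test point must have a large slack in the bent facet, and it cannot have large slacks in most facets at once.

Let $n=2D$, $I_1=\{1,\dots,D\}$ and $I_2=\{D+1,\dots,n\}$. Consider the space
\[
\V=\Big\{x=(\lambda,\sigma,w)\in\R\times\R\times\R^n:\ \sum_{l=1}^nw_l=0\Big\}.
\]
We identify $\V^*$ with $\V$ by the symmetric, nondegenerate (but indefinite) form
\[
\la x,\tilde x\ra=D(\lambda\tilde\sigma+\sigma\tilde\lambda)+\sum_{l=1}^nw_l\tilde w_l .
\]
Gradients, conjugates and adjoints refer to this form. For an invertible operator $R$, we write $R'=(R^*)^{-1}$. With $r=\sqrt{\lambda\sigma}$, our basic function is
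\begin{equation}\label{def-B}
B(x)=-\sum_{l=1}^n\ln(r+w_l)-D,\qquad \lambda,\sigma>0,\quad r+w_l>0\ \ (1\le l\le n).
\end{equation}

To define the bend, fix a nondecreasing function $\chi\in C^\infty(\R)$ that equals $0$ on $(-\infty,-1]$, $\frac12$ on $[-\frac12,\frac12]$, and $1$ on $[1,\infty)$. Let $\Lambda\ge1$ be an absolute constant, chosen in Lemma~\ref{lm-sc}, and let $D\ge16\Lambda^2$. Put
\[
h=\frac{\Lambda}{\sqrt D}\le\frac14,\qquad \theta=\sqrt{1-3h},\qquad v=\frac4h\big((1-h)\lambda-\sigma\big),\qquad \xi=\frac v{4\lambda}.
\]
Thus $v$ is a linear form, and $\sigma/\lambda=1-h-h\xi$. Fix an index $i$, and let $I\in\{I_1,I_2\}$ be the set containing it. With $\chi=\chi(\xi)$, define
\begin{gather*}
u_l=r+w_l+\frac{\chi v}{D}\ \ (l\in I),\qquad u_l=r+w_l\ \ (1\le l\le n,\ l\notin I),\qquad u_0=u_i-v,\\
\phi_1=(1-\chi)u_0+\chi u_i,\qquad \phi_2=\phi_1+8\lambda\chi(1-\chi),
\end{gather*}
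and
\begin{equation}\label{def-Bi}
B_i(x)=-\sum_{l=0}^n\ln u_l+\tfrac12\ln\phi_1+\tfrac12\ln\phi_2-D,\qquad \lambda,\sigma,u_0,\dots,u_n>0 .
\end{equation}
Finally, let $e_l$ be the coordinate vectors of $\R^n$, and define the invertible linear operator
\[
T_ix=(\theta\lambda,\ \sigma/\theta,\ w-va_i),\qquad a_i=e_i-\frac1D\sum_{l\in I}e_l .
\]
For $\xi\le-1$ we have $\phi_1=\phi_2=u_0>u_i$, and for $\xi\ge1$ we have $\phi_1=\phi_2=u_i>u_0$. So the logarithm of the redundant slack cancels. On the half-space $\lambda>0$, this gives
\begin{equation}\label{eq-zones}
B_i=B\quad\text{for }\xi\le-1,\qquad B_i=B\circ T_i\quad\text{for }\xi\ge1 .
\end{equation}

\begin{lemma}\label{lm-sc}
There exist absolute constants $\Lambda\ge1$ and $M\ge9$ with the following property. For $D\ge16\Lambda^2$, each function $G\in\{B,B_1,\dots,B_n\}$ is lower semicontinuous, has an open convex domain, and satisfies
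\begin{equation}\label{eq-loc}
\ddot G>0,\qquad |\dddot G|\le2\sqrt M\,\ddot G^{3/2}
\end{equation}
at all points of its domain. Here the dots denote derivatives along any nonzero direction.
\end{lemma}

The proof is in the Appendix. We call a function $G$ {\em admissible} if it is $C^\infty$ on its domain and $MG$ is an $Mn$-normal barrier for a proper cone in $\V$. Since $(MG)_*(s)=MG_*(s/M)$, the conjugate $G_*$ is then admissible too, and (\ref{eq-conj}) holds for $G$ with $\nu=n$. We need two elementary facts.

\begin{lemma}\label{lm-el}
{\rm (a)} Let $G$ be lower semicontinuous, with a nonempty open connected domain on which it is $C^\infty$ and satisfies (\ref{eq-loc}). If $G(\tau x)=G(x)-n\ln\tau$ for $\tau>0$, then $G$ is admissible.

{\rm (b)} Let $G$ and $\tilde G$ be admissible, and let $P$ be a half-space meeting $\dom G$. If $\tilde G=G$ on $P\cap\dom G$, then $\tilde G=G$ on $P$.
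\end{lemma}
\begin{proof}
(a) Consider the pairs of points that are joined by a segment in $\dom G$. They form a nonempty open subset of $\dom G\times\dom G$. On such a segment, $G$ is convex, and so it is bounded above by its values at the ends. By lower semicontinuity, the subset is also relatively closed. Hence $\dom G$ is convex, and $MG$ is a logarithmically homogeneous self-concordant barrier. A barrier is constant on any line in its domain, so $\ddot G>0$ implies that the cone is pointed.

(b) Otherwise, join a point of $P\cap\dom G$ to a point of $(P\cap\dom\tilde G)\setminus\dom G$. The function $\tilde G$ is bounded above on this segment, while $G$ tends to infinity at the boundary of its domain. This is a contradiction.
\end{proof}

Thus $B$ and all $B_i$ are admissible. Define
\begin{gather*}
\cG=\{G\text{ admissible}:\ G=B\text{ on the half-space }\sigma\ge\lambda\},\qquad \Pi=\{x:\ \sigma\le\lambda\},\\
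\Sigma=\{x\in\Pi:\ \lambda>0,\ \ \tfrac12(\lambda+\sigma)+w_l\ge0\ \ (1\le l\le n)\}.
\end{gather*}
Put $\ell_l=(1,1,ne_l-e)$, so that $\la\ell_l,x\ra=n[\frac12(\lambda+\sigma)+w_l]$.

\begin{lemma}\label{lm-dual}
Let $G\in\cG$. Then $G_*\in\cG$, and $-\nabla G$ maps $\dom G\cap\Pi$ onto $\dom G_*\cap\Pi$. Moreover, $\lambda>0$ on $\dom G$, and $\dom G\cap\Pi\subseteq\Sigma$.
\end{lemma}
\begin{proof}
A point of $\dom B$ is determined by the positive numbers $\sigma/\lambda$ and $r+w_l$, $1\le l\le n$. Let $\tilde r=\frac1n\sum_l\frac1{r+w_l}$. By differentiation,
\begin{equation}\label{eq-gradB}
-\nabla B(x)=\Big(\frac{\tilde r}{r}\lambda,\ \frac{\tilde r}{r}\sigma,\ \Big(\frac1{r+w_l}-\tilde r\Big)_{l=1}^n\Big).
\end{equation}
This map preserves $\sigma/\lambda$ and inverts each $r+w_l$. Hence it is an involution of $\dom B$, and $B_*=B$ by (\ref{eq-conj}).

On $U=\dom B\cap\{\sigma\ge\lambda\}$, the functions $G$ and $B$ have the same values and gradients. Hence $G_*=B$ on $U$, and $G_*\in\cG$ by Lemma~\ref{lm-el}(b). The bijection $-\nabla G$ maps $\dom G\setminus\Pi=U\setminus\Pi$ onto $U\setminus\Pi=\dom G_*\setminus\Pi$. So it also matches the remaining parts of the two domains. Finally, the vectors $(0,1,0)$ and $\ell_l$ lie in the closure of $U\subseteq\dom G_*$. Therefore the corresponding linear forms are positive on $\dom G$.
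\end{proof}

For $G\in\cG$, we define the {\em gluing operation}
\[
(\cP_iG)(x)=\begin{cases}G(T_ix),&\text{if }T_ix\in\Pi,\\ B_i(x),&\text{otherwise.}\end{cases}
\]
It keeps the barrier parameter unchanged, and it acts on the conjugate in a similar way.

\begin{lemma}\label{lm-glue}
Let $G\in\cG$, $\tilde G=\cP_iG$ and $R=T_i$. Then $\tilde G\in\cG$, and
\begin{enumerate}
\item[\rm(i)] $\tilde G=G\circ R$ on the half-space $R^{-1}\Pi$;
\item[\rm(ii)] outside this half-space, $\tilde G$ does not depend on $G$;
\item[\rm(iii)] $\dom\tilde G\cap R^{-1}\Pi\subseteq\Pi$.
\end{enumerate}
The same three properties hold for $(\tilde G_*,G_*,R')$ in place of $(\tilde G,G,R)$.
\end{lemma}
\begin{proof}
Both pieces of $\tilde G$ are infinite for $\lambda\le0$. For $\lambda>0$, the condition $T_ix\in\Pi$ means $\xi\ge2$. For $1\le\xi\le2$, we have $G\circ T_i=B\circ T_i=B_i$ by (\ref{eq-zones}). Hence $\tilde G$ equals $B_i$ on the open set $\{\lambda>0,\ \xi<2\}$, and it equals $G\circ T_i$ on the open set $\{\lambda>0,\ \xi>1\}$. So its domain is open, and (\ref{eq-loc}) holds there. The domain is a union of two intersecting convex sets, and $\tilde G$ is lower semicontinuous on each of the two closed half-spaces bounded by $\sigma=\theta^2\lambda$. By Lemma~\ref{lm-el}(a) and (\ref{eq-zones}), $\tilde G\in\cG$. Properties (i)--(iii) are clear from the definition.

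Let $C=\dom\tilde G\cap R^{-1}\Pi$. In a neighborhood of $C$, we have $\tilde G=G\circ R$. By Lemma~\ref{lm-dual}, $-\nabla\tilde G$ maps $C$ onto
\[
C_*=R^*(\dom G_*\cap\Pi)=\dom(G_*\circ R')\cap(R')^{-1}\Pi .
\]
By (\ref{eq-conj}), $\tilde G_*=G_*\circ R'$ on $C_*$. Now Lemma~\ref{lm-el}(b) gives (i) for the conjugates. The rest of $\dom\tilde G_*$ is the image under $-\nabla\tilde G$ of the open set $\dom\tilde G\setminus C=\dom B_i\setminus R^{-1}\Pi$, on which $\tilde G=B_i$. Together with (\ref{eq-conj}), this gives (ii). Finally, $C\subseteq\Pi$ implies $C_*\subseteq\Pi$, by Lemma~\ref{lm-dual} for $\tilde G$.
\end{proof}

The last lemma says that a fixed point fails to pass most of the bends.

\begin{lemma}\label{lm-count}
For any $x\in\V$ and $I\in\{I_1,I_2\}$, at most half of the indices $i\in I$ satisfy $T_ix\in\Sigma$.
\end{lemma}
\begin{proof}
Put $m_l=\lambda+w_l+v/D$ for $l\in I$, and $m_l=\lambda+w_l$ for the other indices. Let $T_ix\in\Sigma$. Then $\lambda>0$, $v\ge8\lambda$, and $\lambda+(w-va_i)_l\ge0$ for all $l$. Hence all $m_l$ are nonnegative, and $m_i\ge v$. Since $\sum_lm_l=n\lambda+v\le(\frac D4+1)v$, there are at most $\frac D4+1\le\frac D2$ such indices.
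\end{proof}

\section{Lower complexity bound}\label{sc-low}

We use the following model. A method receives $A$, $b$, $c$, $\nu$, a value $t_0>0$, and the exact point of the primal-dual central path for $t_0$. It learns the cone through two oracles, which are part of the problem instance. At any $x\in\E$, the {\em primal oracle} returns the value and all derivatives of $F$ if $x\in\inter K$. Otherwise, it returns a nonzero $\ell\in K^*$ with $\la\ell,x\ra\le0$. The {\em dual oracle} does the same for $F_*$ and $K^*$. The method may be randomized, and its computations between the calls are not restricted.

\begin{theorem}\label{th-low}
There exist absolute constants $c_0,C_0>0$ with the following property. Let $\nu\ge\vt\ge C_0$ and $0<t_0\epsilon\le\vt/8$. Consider the problems (\ref{prob}) with a $\nu$-normal barrier, $\dim\E\le\vt$ and $\nu_\zeta\le\vt$. Suppose that on each of them a method makes at most $J$ oracle calls and, with probability at least $\frac12$, returns an $\epsilon$-solution of the primal or of the dual problem. Then
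\begin{equation}\label{eq-low}
J\ge c_0\sqrt\vt\,\ln\frac{\vt}{t_0\epsilon}.
\end{equation}
The same is true with the condition $\nu_g\le\vt$ in place of $\nu_\zeta\le\vt$.
\end{theorem}
\begin{proof}
By scaling $c$, we may assume that $t_0=M$. Put $D=\lfloor\frac{\vt-1}{2M}\rfloor$. For large $C_0$, we have $D\ge\max\{16\Lambda^2,\frac{\vt}{4M}\}$. Let $N=\lfloor\frac1{6h}\ln\frac D\epsilon\rfloor$. Since $\theta^2\ge e^{-6h}$, we have
\begin{equation}\label{eq-N}
\epsilon\le D\theta^{2N},\qquad N\ge\frac{\sqrt D}{6\Lambda}\ln\frac{\vt}{4t_0\epsilon}-1 .
\end{equation}
In Steps 1--4, we work with barriers of parameter $Mn\le\vt-1$.

\medskip\noindent{\bf 1. The barriers.} Take indices $i_1,\dots,i_N$, with $i_k\in I_1$ for odd $k$ and $i_k\in I_2$ for even $k$. Let $G_N=B$. For $k=N,\dots,1$, define
\[
\begin{array}{lll}
G_{k-1}=\cP_{i_k}G_k,& R_k=T_{i_k},&\text{if $k$ is odd},\\[3pt]
G_{k-1}=\big(\cP_{i_k}(G_k)_*\big)_*,\quad& R_k=T_{i_k}',\quad&\text{if $k$ is even}.
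\end{array}
\]
All these functions belong to $\cG$. For both parities, the triple $(G_{k-1},G_k,R_k)$ and its conjugate triple have properties (i)--(iii) of Lemma~\ref{lm-glue}. Let $F=MG_0$, and let $K$ be the closure of its domain. Put $L_k=R_k\cdots R_1$ and $H_k=L_k^{-1}\Pi$, where $L_0$ is the identity. We claim that for $0\le k\le N$
\begin{equation}\label{eq-chain}
G_0=G_k\circ L_k\ \text{ on }H_k,\qquad G_0\text{ outside }H_k\text{ depends only on }i_1,\dots,i_k .
\end{equation}
For $k=0$ this is clear. Assume it for $k-1$, and let $x\in H_k\cap\dom(G_k\circ L_k)$. By (i) and (iii), $x\in H_{k-1}$ and $G_0(x)=G_{k-1}(L_{k-1}x)=G_k(L_kx)$. Lemma~\ref{lm-el}(b) extends this equality to $H_k$. For $x\notin H_k$, we use the induction hypothesis if $x\notin H_{k-1}$, and property (ii) otherwise. The same proof gives (\ref{eq-chain}) for the conjugates, with $L_k'=R_k'\cdots R_1'$ in place of $L_k$.

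\medskip\noindent{\bf 2. The oracles.} The {\em depth} of a primal point $x$ is the least $k\in\{0,\dots,N\}$ with $L_kx\notin\Sigma$. It equals $N$ if there is no such $k$. For dual points, we use $L_k'$. Let us show that, at a point of depth $k$, a valid answer can be computed from $i_1,\dots,i_k$. By symmetry, we consider a primal point. The case $k=N$ is trivial, so let $L_kx\notin\Sigma$.

Suppose that $x\notin H_k$. By (\ref{eq-chain}), $F$ is known on the open half-space $\V\setminus H_k$. This suffices if $F(x)<\infty$. Otherwise, join $x$ to a point of $\dom F\setminus H_k$. Such points exist near $L_k^{-1}(1,1,0)$. The segment meets the boundary of $K$ outside $H_k$. A supporting hyperplane at this boundary point is determined by the local shape of $K$, and it separates $x$ from $\inter K$.

Suppose now that $L_kx\in\Pi\setminus\Sigma$. Then $\la\ell_l,L_kx\ra\le0$ for some $l$. (If the first coordinate of $L_kx$ is nonpositive, then so is the sum of these $n$ numbers.) The vector $\ell_l$ is a limit of points of $\dom B\cap\{\sigma=\lambda\}\subseteq\dom(G_k)_*\cap\Pi$. By (\ref{eq-chain}) for the conjugates, $L_k^*\ell_l\in K^*$. This vector is a valid answer.

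We fix oracles that answer in this way.

\medskip\noindent{\bf 3. The problem.} Let $W_1$ be the span of $\{a_i:\ i\in I_1\}$, and let $W_2$ be its orthogonal complement in the space of vectors with zero sum. Note that $a_i\in W_2$ for $i\in I_2$. Put $\V_j=\{x\in\V:\ w\in W_j\}$. We take $c=(1,0,0)$ and the constraints $\lambda=1$, $x\in\V_1$. Then (\ref{prob}) becomes
\begin{equation}\label{prob-hard}
\min\{D\sigma:\ (1,\sigma,w)\in K\cap\V_1\}=\max\{-D\sigma:\ (1,\sigma,w)\in K^*\cap\V_2\}.
\end{equation}
By (\ref{eq-gradB}), the pair $x=s=(1,1,0)$ is strictly feasible and $-\nabla F(x)=Ms$. So it is the central point for $t_0=M$. None of these input data depends on the indices.

For $i\in I_1$, the operator $T_i$ maps $\V_1$ onto itself. For $i\in I_2$ and $x\in\V_1$, we have $w\perp a_i$. Hence $\la(\theta\lambda,\sigma/\theta,w),T_i\tilde x\ra=\la x,\tilde x\ra$ for all $\tilde x$, which means that $T_i'x=(\theta\lambda,\sigma/\theta,w)$. Therefore $L_k$ maps $\V_1$ onto itself, and acts there on the first two coordinates by
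\[
(\lambda,\sigma)\mapsto(\theta^k\lambda,\theta^{-k}\sigma).
\]
The same is true for $L_k'$ on $\V_2$. By (\ref{eq-chain}), the points $L_N^{-1}(\theta^N,\sigma,0)$ with small $\sigma>0$ are primal feasible, and their objective values tend to zero with $\sigma$. The same holds in the dual problem. Hence $f^*=0$.

Let $x$ be a primal $\epsilon$-solution. By (\ref{eq-N}), $\sigma\le\theta^{2N}$, so $x\in K\cap H_k$ for every $k\le N$. Then $x$ is a limit of points of $\dom F\cap H_k$, and the first coordinate of $L_kx$ is $\theta^k>0$. By (\ref{eq-chain}) and Lemma~\ref{lm-dual}, $L_kx\in\Sigma$. The dual case is the same. Thus {\em every $\epsilon$-solution has depth $N$.}

\medskip\noindent{\bf 4. Random indices.} Choose the indices independently and uniformly, and fix the random bits of the method. We may assume that it makes exactly $J$ calls, and we regard its output as query number $J+1$. Let $k_j$ be the largest depth among the first $j$ queries, with $k_0=0$. By Step 2 and induction on $j$, the event $\{k_j=k\}$ is determined by $i_1,\dots,i_k$, and on this event so is the next query. Hence, given $k_j$ and $i_1,\dots,i_{k_j}$, the next query is fixed, and the later indices are still independent and uniform.

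Let this query be a primal point $x$. For odd $k>k_j$, we have $L_kx=T_{i_k}(L_{k-1}x)$. By Lemma~\ref{lm-count}, given all preceding indices, this point belongs to $\Sigma$ with probability at most $\frac12$. For a dual point, the same holds for even $k$. Therefore
\[
{\rm Prob}\,\{k_{j+1}-k_j>2l\}\le2^{-l},\qquad l=0,1,\dots
\]
So the expectation of $k_{j+1}-k_j$ is at most $4$. By Step 3, success requires $k_{J+1}=N$. By Markov's inequality, its probability is at most $4(J+1)/N$. Averaging over the random bits, we get $J\ge\frac N8-1$. Since $\frac{\vt}{t_0\epsilon}\ge8$ and $C_0$ is large, (\ref{eq-N}) yields (\ref{eq-low}).

\medskip\noindent{\bf 5. The value of $\nu$.} Add a variable $x_0\ge0$ with the barrier $-(\nu-Mn)\ln x_0$, where $\nu-Mn\ge1$. The new barrier is $\nu$-normal, and the dimension is $n+2\le\vt$. If $x_0$ has unit cost and enters no equality constraint, then $\zeta$ changes by a constant, and $\nu_\zeta\le Mn\le\vt$. If it has zero cost and we add the constraint $x_0=1$, then $\nu_g\le Mn\le\vt$. In both cases we have added a known independent problem, so an $\epsilon$-solution of the new problem contains an $\epsilon$-solution of (\ref{prob-hard}).
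\end{proof}

With the safe step and fixed $\beta$ and $\delta$, method (\ref{met}) makes one call of the dual oracle per iteration. So Theorems~\ref{th-up} and~\ref{th-low} give the following statement.

\begin{corollary}\label{cor-opt}
Under the conditions of Theorem~\ref{th-low}, the worst-case number of oracle calls needed for an $\epsilon$-solution of the problem with barrier parameter at most $\vt$ is
\[
\Theta\Big(\sqrt\vt\,\ln\frac{\vt}{t_0\epsilon}\Big).
\]
If $t_0\epsilon\le\vt^2/\nu$ or $\nu=O(\vt)$, then the same is true for finding a primal-dual pair with duality gap at most $\epsilon$. Method (\ref{met}) attains these bounds.
\end{corollary}

The construction also covers the classical setting of \cite{NN}.

\begin{corollary}\label{cor-body}
Let $\nu$ be large enough and $0<\epsilon\le\frac14$. Consider the minimization of a linear function over a compact convex set of dimension at most $\nu$. The set is given by its analytic center and by an oracle, as above, for a $\nu$-self-concordant barrier. Then, in the worst case, $\Omega(\sqrt\nu\ln\frac1\epsilon)$ calls are needed to find a feasible point whose error is at most $\epsilon$ times the variation of the objective over the set.
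\end{corollary}
\begin{proof}
Take $D=\lfloor\frac{\nu}{3M}\rfloor$. Intersect the primal feasible set in (\ref{prob-hard}) with $\{\sigma\le2\}$, and use the barrier $F-MD\ln(2-\sigma)$, whose parameter is at most $3MD$. On this set, $\sigma$ ranges over $[0,2]$. Since $\la\ell_l,x\ra\ge0$ on $K$, we have $w_l\ge-\frac32$, so the set is bounded. By (\ref{eq-gradB}), its analytic center is $(1,1,0)$. Now apply Steps 1--4 with $N=\lfloor\frac1{6h}\ln\frac1{2\epsilon}\rfloor$.
\end{proof}

\section{Conclusion}\label{sc-conc}

\noindent{\bf 1.} The dependence on $\min\{\nu_g,\nu_\zeta\}$ found in \cite{Asym} is a consequence of logarithmic homogeneity. It requires neither a symmetric cone nor the functional proximity measure.

\medskip\noindent{\bf 2.} In the barrier oracle model, the resulting bound is optimal up to an absolute constant, jointly in the barrier parameter and the accuracy. For a primal-dual pair at low accuracy, $t_0\epsilon>\vt^2/\nu$, our upper and lower bounds still differ by an additive term of order $\sqrt\vt\ln\frac\nu\vt$.

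\medskip\noindent{\bf 3.} Theorem~\ref{th-low} says nothing about methods that use an explicit description of the cone. In LO and SDO, one can for instance construct better barriers \cite{LS,SZ}. Example~\ref{ex-sdo} concerns only method (\ref{met}). The theorem shows that a worst-case improvement must use more than self-concordance and local information on the two given barriers.

\section{Appendix. Proof of Lemma~\ref{lm-sc}}\label{sc-app}

Fix a point and a direction, and put $\mu=\dot\lambda/\lambda$ and $\eta=\frac12(\dot\sigma/\sigma-\dot\lambda/\lambda)$. Then
\begin{equation}\label{eq-r}
\dot r=r(\mu+\eta),\qquad \ddot r=-r\eta^2,\qquad \dddot r=3r\eta^2(\mu+\eta),\qquad \dot\xi=-\frac{2\sigma\eta}{h\lambda}.
\end{equation}
Since $\ddot\xi=-2\mu\dot\xi$, any function of the form $f=\lambda\Phi(\xi)$ satisfies
\begin{equation}\label{eq-persp}
\dot f=\mu f+\lambda\Phi'\dot\xi,\qquad \ddot f=\lambda\Phi''\dot\xi^2,\qquad \dddot f=\lambda\dot\xi^2(\Phi'''\dot\xi-3\mu\Phi'').
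\end{equation}
For a positive function $f$, the second and the third derivatives of $\ln f$ are
\begin{equation}\label{eq-log}
\frac{\ddot f}f-\Big(\frac{\dot f}f\Big)^2\qquad\text{and}\qquad \frac{\dddot f}f-3\frac{\ddot f}f\cdot\frac{\dot f}f+2\Big(\frac{\dot f}f\Big)^3 .
\end{equation}
For each of our functions, we define
\[
\pi_l=\frac{\dot u_l}{u_l},\qquad P^2=\sum_l\pi_l^2,\qquad Q^2=\eta^2\sum_l\frac r{u_l},\qquad E^2=P^2+Q^2 ,
\]
with $P,Q,E\ge0$. The sums run over all slacks of the function.

\medskip\noindent{\bf 1. The function $B$.} Here $u_l=r+w_l$ and $\sum_lu_l=nr$. So $\mu+\eta$ is a convex combination of the $\pi_l$, and $|\mu+\eta|\le P$. By (\ref{eq-r}) and (\ref{eq-log}),
\[
\ddot B=E^2,\qquad |\dddot B|\le6PQ^2+2P^3\le6E^3 .
\]
If $E=0$, then $\eta=\mu=0$ and $\dot w=0$. This proves (\ref{eq-loc}) for $B$ with any $M\ge9$. In view of (\ref{eq-zones}), it also proves (\ref{eq-loc}) for $B_i$ at the points with $|\xi|>1$.

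In Steps 2--4, we consider $B_i$ at a point with $|\xi|\le1$. By homogeneity, we assume that $\lambda=1$ there. Then $\sigma\in[\frac12,1]$ and $|v|\le4$. The constants in $O(\cdot)$ depend only on $\chi$, and not on $\Lambda$ or $D$.

\medskip\noindent{\bf 2. The slacks.} By (\ref{eq-r}), $\dot\xi^2\le4D\eta^2/\Lambda^2$. By (\ref{eq-persp}), the second derivative of $\chi v/D$ is $O(\eta^2/\Lambda^2)$. Hence, for large $\Lambda$,
\begin{equation}\label{eq-conc}
\tfrac12r\eta^2\le-\ddot u_l\le\tfrac32r\eta^2,\qquad 0\le l\le n .
\end{equation}
This holds for every $w$. For $|\xi|>1$, the function $\chi v$ is locally linear. Thus all $u_l$ are concave on $\{\lambda,\sigma>0\}$, and $\dom B_i$ is open and convex.

Write $\{0,i\}=\{j,k\}$, where $|\pi_j|\le|\pi_k|$, and put $W=\max_{l\ne k}|\pi_l|$. Then
\begin{equation}\label{eq-W}
\pi_k^2+W^2\le P^2 .
\end{equation}
The sum $S=\sum_{l\ne k}u_l$ has $n$ terms, and it equals $nr+\chi v$ or $nr+(\chi-1)v$. Since $n\ge32$, we have $\frac12nr\le S\le2nr$. By the Cauchy--Schwarz inequality, $Q^2\ge\eta^2rn^2/S\ge D\eta^2$. Hence
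\begin{equation}\label{eq-small}
|\eta|\le E/\Lambda,\qquad |\dot\xi|\le2E/\Lambda .
\end{equation}
By (\ref{eq-r}) and (\ref{eq-persp}), $\dot S/S=\mu+O(E/\Lambda)$. This ratio is a convex combination of the $\pi_l$ with $l\ne k$. Therefore
\begin{equation}\label{eq-mu}
|\mu|\le W+O(E/\Lambda).
\end{equation}
In particular, $E=0$ only for the zero direction. Using (\ref{eq-r}), (\ref{eq-persp}) and $\dot\xi^2/D\le4\eta^2$, we also get
\begin{equation}\label{eq-third}
\dddot u_l=O(r\eta^2E),\qquad 0\le l\le n .
\end{equation}

\medskip\noindent{\bf 3. The functions $\phi_1$ and $\phi_2$.} Recall that $u_i-u_0=v=4\xi$, and that $(\chi-\frac12)v\ge0$. Hence
\[
\phi_1-\tfrac12(u_0+u_i)=(\chi-\tfrac12)v\ge0,\qquad \max\{u_0,u_i\}-\phi_1=|v|\min\{\chi,1-\chi\}\le8\chi(1-\chi).
\]
Since $\chi=\frac12$ for $|\xi|\le\frac12$, we conclude that
\begin{equation}\label{eq-phi}
\phi_2\ge\phi_1\ge\tfrac12(u_0+u_i)\ge2|\xi|,\qquad \phi_2\ge\max\{u_0,u_i,1\}.
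\end{equation}
The difference $\phi_2-u_j$ has the form $\lambda\Phi(\xi)$. Thus
\[
\dot\phi_1=(1-\chi)u_0\pi_0+\chi u_i\pi_i+\chi'v\dot\xi,\qquad \dot\phi_2=u_j\pi_j+(\phi_2-u_j)\mu+O(|\dot\xi|).
\]
By (\ref{eq-small}), (\ref{eq-mu}) and (\ref{eq-phi}),
\begin{equation}\label{eq-phi1}
\frac{|\dot\phi_1|}{\phi_1}\le|\pi_k|+O(E/\Lambda),\qquad \frac{|\dot\phi_2|}{\phi_2}\le W+O(E/\Lambda).
\end{equation}
Further, $\phi_m=u_0+\lambda\Phi_m(\xi)$ for $m=1,2$. The function $\Phi_m$ is affine on $[-\frac12,\frac12]$, and $\phi_m\ge1$ for $|\xi|\ge\frac12$. Hence (\ref{eq-persp}) gives
\begin{equation}\label{eq-phi2}
\frac{\ddot\phi_m}{\phi_m}=\frac{\ddot u_0}{\phi_m}+O(E^2/\Lambda^2),\qquad \frac{\dddot\phi_m}{\phi_m}=\frac{\dddot u_0}{\phi_m}+O(E^3).
\end{equation}

\medskip\noindent{\bf 4. The derivatives of $B_i$.} We have $\ddot u_0=\ddot u_i\le0$, and $\frac1{\phi_m}\le\frac12(\frac1{u_0}+\frac1{u_i})$ by (\ref{eq-phi}). Using (\ref{eq-conc}), (\ref{eq-W}), (\ref{eq-phi1}) and (\ref{eq-phi2}), we obtain
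\begin{align*}
\ddot B_i&=P^2-\sum_{l=0}^n\frac{\ddot u_l}{u_l}+\frac12\sum_{m=1}^2\Big[\frac{\ddot\phi_m}{\phi_m}-\Big(\frac{\dot\phi_m}{\phi_m}\Big)^2\Big]\\
&\ge\frac12P^2-\frac12\sum_{l=0}^n\frac{\ddot u_l}{u_l}-O(E^2/\Lambda)\ \ge\ \frac12P^2+\frac14Q^2-O(E^2/\Lambda).
\end{align*}
We fix $\Lambda$ so large that $\ddot B_i\ge\frac18E^2$. By (\ref{eq-log}), (\ref{eq-conc}) and (\ref{eq-third}), the third derivative of $\sum_l\ln u_l$ is $O(Q^2E+Q^2P+P^3)=O(E^3)$. Since $\phi_m\ge\frac12u_0$, relations (\ref{eq-phi1}) and (\ref{eq-phi2}) give the same bound for $\ln\phi_m$. Hence $|\dddot B_i|=O(E^3)$, and (\ref{eq-loc}) holds with an absolute constant $M$.

\medskip\noindent{\bf 5. Lower semicontinuity.} The inequalities $\phi_2\ge\phi_1\ge\frac12\max\{u_0,u_i\}$ hold on the whole domain of $B_i$. Therefore
\[
B_i\ge-\sum_{l\ne0,i}\ln u_l-\ln\min\{u_0,u_i\}-\ln2-D .
\]
Take a convergent sequence on which $B_i$ is bounded above. All slacks are bounded above on it, and so they are bounded away from zero. At every point of the domain, some $n$ of the slacks have sum at most $2nr$. Hence $r$ is bounded away from zero too. So the limit belongs to $\dom B_i$, where $B_i$ is continuous. The same argument applies to $B$. \qed

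\end{document}
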